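# Confidence and Uncertainty Assessment for Random Forests without Honesty

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Random Forest uses the same responses to select its splits and to compute its predictions. Existing confidence intervals for greedy forests exclude this double use and require *honest* trees. We show that honesty is not needed. Consider subsampled forests of balanced CART, Gini or maximum mean discrepancy trees whose leaves grow at least like a power of $\log n$. Outside a set of test points of vanishing measure, their predictions are asymptotically normal around the true conditional expectation. Half-sampling gives confidence intervals, and Hilbert space confidence balls, with asymptotically exact coverage. The proof rests on a stability property of greedy splitting: if the data near a test point are translated, the leaves move with them.

## 1 Introduction

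Given i.i.d. observations $(X_i,Y_i)\in[0,1]^p\times\mathbb R^d$, a Random Forest (Breiman, 2001) produces weights $\hat w_i(x)$ and the estimator
$$\hat\mu_n(x)=\sum_{i=1}^n\hat w_i(x)f(Y_i)\qquad\text{of}\qquad \mu(x)=\mathbb E[f(Y)\mid X=x].$$
The choice $f(y)=y$ gives regression, indicators give distribution functions (Meinshausen, 2006), and kernel features give the Distributional Random Forest (DRF) of Ćevid et al. (2022).

Wager and Athey (2018) proved asymptotic normality for regression forests, and Näf et al. (2023) did so for DRF. Both assume honesty: a response that helps to place the splits of a tree may not enter its leaf averages. Breiman's trees are not honest, and there is a real obstacle to inference with them. A leaf with $k$ observations is selected because its average is unusual, which distorts that average by an amount of order $k^{-1/2}$. Averaging over subsamples of size $s\ll n$ reduces the standard deviation to roughly $\sqrt{s/n}\,k^{-1/2}$, but leaves the bias unchanged. Inference is possible only if the distortions cancel.

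We prove two main results. First, the distortions do cancel at most test points, and the Hájek projection of a non-honest greedy tree is not degenerate. Second, the forest is asymptotically normal around $\mu(x)$, and half-sampling approximates its distribution.

### 1.1 Contributions

To our knowledge, this is the first central limit theorem centered at the true target for forests of deep greedy trees that reuse their responses. Every split exactly maximizes the usual criterion over the admissible cuts. There is no sample splitting, random threshold or bias correction. The responses may be multivariate, discrete, skewed and heteroscedastic. For uniform covariates, we obtain every polynomial order of standard error allowed by the two honest theorems above (Appendix B).

The argument has three parts.

1. We show that the best cut of a small node beats its competitors at all relevant scales, although the node was itself selected by the data. This is possible because a tree that is forbidden to cut inside a strip does not depend on the order of the observations in that strip.
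2. We deduce that translating the data near $x$ translates the leaves. In expectation, the prediction at $x$ can then be replaced by its average over many neighboring leaves. The selection effects cancel in this average, because each observation belongs to exactly one leaf.
3. The same replacement shows that the tree is correlated with an explicit linear statistic. This bounds its Hájek projection from below.

### 1.2 Previous Work

Inference for the true target has been developed for honest forests (Wager and Athey, 2018; Athey et al., 2019; Syrgkanis and Zampetakis, 2020; Näf et al., 2023; Kundu and Linero, 2026) and for partitions that ignore the responses (Cattaneo, Klusowski and Underwood, 2023). Mentch and Hooker (2016) and Peng et al. (2022) allow general base learners. Their limits are centered at the expectation of the forest and assume a lower bound on the Hájek projection, which Peng et al. verify for non-adaptive trees.

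For non-honest trees, Scornet et al. (2015) prove consistency in additive models. The closest result to ours is that of Wager and Walther (2015), who bound the selection effect in balanced trees by $k^{-1/2}$ up to logarithmic factors. This bound exceeds the standard deviation of the forest, so it cannot justify the usual intervals.

Some restrictions on the forest are known to be needed. Wager (2014) observed bias of CART forests near the boundary. Unbalanced greedy trees can have poor pointwise accuracy (Cattaneo, Klusowski and Yu, 2025), and bootstrapped forests with a fixed node size can be inconsistent (Chetverikov et al., 2026).

We borrow the exchangeable-pair approach to anti-concentration from Stein's method (Chen et al., 2011) and the tensor decomposition of Smolyak (1963). Our averaging step is a form of mass transport (Lyons and Peres, 2016), and our covariance calculation is related to the optimism identity discussed by Efron (2004).

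*Outline:* Section 2 defines the forest. Section 3 states the assumptions and results, Section 4 gives applications, and Section 5 concludes. All proofs are in Appendix A.

## 2 Background

### 2.1 Notation

A *box* $A$ is a product of intervals, with side lengths $w_j(A)$ and volume $|A|$. Hilbert spaces are separable. The constants $c,C>0$ depend only on the constants in the assumptions and may change from line to line. We write $b\lesssim b'$, or $b=\tilde O(b')$, if $|b|\le(\log s)^Cb'$. We write $b\asymp b'$ if the ratio lies between two positive constants.

### 2.2 Forests without Honesty

Fix a Hilbert space-valued feature map $\phi$. A cut $\mathbf c=(j,t)$ divides a node with $N$ observations into $N_L$ observations with $X_{ij}\le t$ and $N_R$ others. Its score is
$$\Gamma(\mathbf c)=\frac{N_LN_R}{N}\,\|\bar\phi_L-\bar\phi_R\|^2, \tag{1}$$
where $\bar\phi_L,\bar\phi_R$ are the two averages of $\phi(Y_i)$. This is the CART criterion for $\phi(y)=y$, the Gini criterion for class indicators, and the maximum mean discrepancy (MMD) criterion of DRF for $\phi(y)=K(y,\cdot)$ with a kernel $K$.

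Grow a tree on $Z_i=(X_i,Y_i)$, $i\le s$, with auxiliary randomness $\Theta$, and let $L(x)$ be the leaf containing $x$. Its prediction $T(x)$ is the average of $f(Y_i)$ over those same observations that lie in $L(x)$. As in the honest theory, we consider the forest with infinitely many trees,
$$\hat\mu_n(x)=\binom ns^{-1}\sum_{i_1<\dots<i_s}\mathbb E_\Theta\,T(x;\Theta,Z_{i_1},\dots,Z_{i_s}).$$

## 3 Theoretical Development

### 3.1 Forest Construction and Assumptions

The trees are built as follows.

- **(F1)** (*Candidates*) Each node receives a nonempty set of candidate coordinates. These sets form $\Theta$. They are i.i.d., independent of the data, and equal to $\{j\}$ with probability at least $\pi/p>0$ for each $j$.
- **(F2)** (*Balance*) A node with $N<2k$ observations is a leaf. Otherwise, a cut is *admissible* if it uses a candidate coordinate and $N_L,N_R\ge\max(\alpha N,k)$, where $0<\alpha\le0.2$.
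- **(F3)** (*Greedy splits*) The admissible cut maximizing (1) is used, with its threshold at an observed value in the node. Ties go to the smallest $(j,t)$.

Condition (F1) holds for `mtry` equal to one and for the Poisson-distributed `mtry` of Athey et al. (2019). For the data and the feature map we assume the following, with a constant $M\ge2$.

- **(D1)** The density of $X$ lies between constants $q_->0$ and $q_+<\infty$ on $[0,1]^p$.
- **(D2)** $(X,Y)$ has a density $q$ with respect to the product of Lebesgue measure and a $\sigma$-finite measure, and $\|\sqrt{q(x,\cdot)}-\sqrt{q(x',\cdot)}\|_{L^2}\le M|x-x'|$.
- **(K1)** $\mathbb E[e^{\|\phi(Y)\|/M}\mid X=x]\le2$ for all $x$.
- **(K2)** For all $x$, the eigenvalues $\gamma_1\ge\gamma_2\ge\dots$ of $\operatorname{Cov}(\phi(Y)\mid X=x)$ satisfy $\gamma_1\ge1/M$ and $\sum_i\min(\gamma_i,\theta)\le M\theta^{1/M}$ for $0<\theta\le1$.

A Hilbert space-valued target $f$ is *regular at $x$* if it satisfies the moment bound in (K1) and $\operatorname{Var}(\langle e,f(Y)\rangle\mid X=x)\ge1/M$ for some unit vector $e$. It need not be related to $\phi$.

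Finally, put $\nu=s/n$ and
$$\omega=\frac{\alpha\pi q_-}{p\,q_+\log(1/\alpha)},$$
and fix $0<\kappa<2\omega/(1+2\omega)$.

- **(F4)** (*Sizes*) $k\le s^\kappa$ and $(\log n)^{C_*}\le n/s\le k^{c_*}$.

The constants $c_*,C_*>0$ are determined in the proof and depend only on $p,\alpha,\pi,\kappa,q_\pm,M$. The first inequality in (F4) is an undersmoothing condition. The others allow both polylogarithmic and polynomial leaf sizes.

### 3.2 Asymptotic Normality

Honesty is normally used to control the bias and the Hájek projection of a tree. Our first result controls both without it.

**Theorem 1.** *Assume (F1)–(F4), (D1), (D2), (K1) and (K2). For large $n$ there is a deterministic set $\mathcal E_n\subset[0,1]^p$ of Lebesgue measure at most $\nu^c$ with the following property. For every $x\notin\mathcal E_n$ and every real-valued $f$ regular at $x$,*
$$|\mathbb E\,T(x)-\mu(x)|\lesssim\frac{\nu}{\sqrt k},\qquad s\operatorname{Var}\big(\mathbb E[T(x)\mid Z_1]\big)\ge\frac{\nu^{1/16}}k .$$

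The set $\mathcal E_n$ does not depend on $f$. In the remaining results, $x=x_n\notin\mathcal E_n$ is any sequence of test points, and $f=f_n$ is any sequence of targets regular at $x_n$. All limits are therefore uniform over such points and targets.

**Theorem 2.** *Under the assumptions of Theorem 1, let $f$ be real-valued and $\sigma_n^2=\operatorname{Var}\hat\mu_n(x)$. Then $c\,\nu^{17/16}/k\le\sigma_n^2\lesssim\nu/k$, and*
$$\frac{\hat\mu_n(x)-\mu(x)}{\sigma_n}\xrightarrow{D}N(0,1).$$

### 3.3 Approximation of the Sampling Distribution

We use the half-sampling scheme of Näf et al. (2023). Let $\mathcal S$ contain each index independently with probability $1/2$, and let $\hat\mu_n^{\mathcal S}$ be the forest built from the observations in $\mathcal S$, with the same $s$ and $k$. Set $\hat\mu_n^{\mathcal S}=\hat\mu_n$ if $|\mathcal S|<n/4$. Write $\mathbb E^*$ for expectation given the data.

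**Theorem 3.** *Under the assumptions of Theorem 1, the following hold.*

*(i) For real-valued $f$, the estimator $\hat\sigma_n^2=\mathbb E^*(\hat\mu_n^{\mathcal S}(x)-\hat\mu_n(x))^2$ satisfies $\hat\sigma_n^2/\sigma_n^2\to1$ in probability.*

*(ii) For Hilbert space-valued $f$ and $u\in(0,1)$, let $\hat r_n$ be the $u$-quantile of $\|\hat\mu_n^{\mathcal S}(x)-\hat\mu_n(x)\|$ given the data. Then*
$$\mathbb P\big(\|\hat\mu_n(x)-\mu(x)\|\le\hat r_n\big)\to u.$$

In particular, $\hat\mu_n(x)\pm1.96\,\hat\sigma_n$ is an asymptotic 95% confidence interval for the regression function when the forest consists of non-honest CART trees.

## 4 Application: Parameters of the Conditional Distribution

Conditional variances and correlations are smooth functions of finitely many conditional moments. So is the conditional average treatment effect under strong ignorability, if the treatment indicator is included in the response.

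**Corollary 4.** *Under the assumptions of Theorem 1, let $f$ take values in $\mathbb R^m$ with $\operatorname{Cov}(f(Y)\mid X=x)\succeq I/M$. Let $g:\mathbb R^m\to\mathbb R^{m'}$ have bounded first and second derivatives in a ball of fixed radius around $\mu(x)$, and suppose that its Jacobian $J$ at $\mu(x)$ satisfies $JJ^\top\succeq I/M$. Let $\hat J$ be the Jacobian at $\hat\mu_n(x)$ and $\hat\Sigma_n=\mathbb E^*(\hat\mu_n^{\mathcal S}(x)-\hat\mu_n(x))^{\otimes2}$. Then*
$$(\hat J\hat\Sigma_n\hat J^\top)^{-1/2}\big(g(\hat\mu_n(x))-g(\mu(x))\big)\xrightarrow{D}N(0,I).$$

Quantiles can be handled by inverting a test. Let $\hat F(y)$ and $\hat\sigma(y)$ be the estimate and its standard error for $f=1\{\cdot\le y\}$. Suppose that $\mathbb P(Y\le y_0\mid X=x)=u$ and $u(1-u)\ge1/M$. Then $\{y:|\hat F(y)-u|\le1.96\,\hat\sigma(y)\}$ covers $y_0$ with asymptotic probability 95%.

For $f(y)=K(y,\cdot)$ with $K(y,y)\le1$, the Hilbert norm dominates the supremum norm. Theorem 3(ii) therefore also gives a band for the conditional mean embedding that is valid simultaneously in $y$.

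## 5 Conclusion

For balanced greedy forests, slowly growing leaves can replace honesty. The usual half-sampling procedure then needs no adjustment.

The result has limits. It does not cover Breiman's default combination of bootstrap samples, bounded leaves, unrestricted cuts and fixed `mtry`. The feature map is fixed rather than redrawn at each node. Condition (D2) is stronger than the Lipschitz conditions of the honest theory, and a small set of test points is excluded. The exponents $c_*$ and $C_*$ are not optimized and give no practical tuning rule. The smallest leaf size that permits inference remains to be determined.

## Appendix A. Derivations and Proofs

### A.1 Preliminaries

Until Section A.6 we study a single tree on $Z=(Z_1,\dots,Z_s)$, with $s$ large. Its depth is at most $C\log s$ by (F2). By (D1), (D2) and Cauchy–Schwarz, $\mu$ is Lipschitz. Choose $\alpha'<\alpha q_-/q_+$ and $a\in(0,1/4]$ such that
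$$\omega'=\frac{\alpha'\pi}{p\log(1/\alpha)}\qquad\text{satisfies}\qquad\omega'\,\frac{1-\kappa}\kappa\ge\frac12+4a .$$

We use a small parameter
$$k^{-c_0}\le\varepsilon\le(\log s)^{-C_0}. \tag{2}$$
Finitely many fixed powers of $\varepsilon$ will occur. Their exponents, and the exponents hidden in $\lesssim$, do not depend on $c_0$ or $C_0$. We take $C_0$ so large that each hidden logarithmic factor is at most $\varepsilon^{-1/10}$. We take $c_0$ so small that each positive power of $\varepsilon$ that occurs is at least $k^{-a/10}$.

**Lemma 5.** *Let $(X_i,U_i)$, $i\le s$, be i.i.d., where $X$ has a bounded density on $[0,1]^p$ and $U$ is Hilbert space-valued with $\mathbb E[\exp(c\|U\|^{1/2})\mid X]\le C$. With probability at least $1-s^{-11}$, all boxes $R$ satisfy*
$$\Big\|\sum_{X_i\in R}U_i-s\,\mathbb E[U;X\in R]\Big\|\lesssim\sqrt{s\,\mathbb E[\|U\|^2;X\in R]}+1 .$$

*Proof.* Truncate $U$ at $(\log s)^4$. This changes the expected sums by $o(1)$, and it changes the sample with probability smaller than any power of $1/s$. For boxes with corners in $s^{-1}\mathbb Z^p$, use Bernstein's inequality in Hilbert spaces (Pinelis, 1994) and a union bound. Any other box differs from a possibly empty grid box inside it by a subset of $2p$ grid slabs of width $1/s$. With the required probability, all such slabs contain at most $(\log s)^2$ points. ∎

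Let $\Omega$ be the event on which Lemma 5 holds for the following choices of $U$: the constant $1$; $f(Y)$ and $\phi(Y)$ centered by their conditional means; the tensor squares of these two; and two fixed projections of the centered $\phi(Y)$, specified in Lemma 7. Then $\mathbb P(\Omega^c)\le s^{-10}$. By Cauchy–Schwarz, $\Omega^c$ contributes $O(s^{-2})$ to the expectations below, and we omit these terms.

Write $N(R)$ for the number of observations in $R$. On $\Omega$, every node satisfies $N(A)=(1+o(1))\,s\,\mathbb P(X\in A)\asymp s|A|$. Hence every split gives each child a fraction between $\alpha'$ and $1-\alpha'$ of the side that is cut, and all leaves have volume $\asymp k/s$.

**Lemma 6.** *Fix data in $\Omega$ and a point $z$.*

*(a) $\mathbb E_\Theta\operatorname{diam}L(z)\le Ck^{-1/2-4a}$.*

*(b) There is $C_1\ge1$ such that, for $u\ge2$, the following holds except with $\Theta$-probability $\tilde O(1/u)$. Any nodes $z\in B\subset A$ with $|A|\ge u^{C_1}|B|$ satisfy $w_j(A)\ge u\,w_j(B)$ for all $j$.*

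*Proof.* By (F1), each split on the path to $z$ multiplies the $j$th side by a factor with conditional mean at most $1-\alpha'\pi/p$. The path has at least $\log(s/2k)/\log(1/\alpha)$ splits. Thus $\mathbb E_\Theta w_j(L(z))\le(2k/s)^{\omega'}$, and (a) follows from $k\le s^\kappa$.

Put $r=\lceil2p\log u/(\alpha'\pi)\rceil$. By Markov's inequality, $r$ consecutive splits fail to shrink a given side by the factor $u$ with probability at most $1/u$. Take a union bound over sides and starting depths. Nodes whose volume ratio is at least $\alpha'^{-r}$ are at least $r$ splits apart, which proves (b). ∎

**A locally homogeneous law.** Say that $x$ is *clear* in a tree if, for every node $A\ni x$ and every $j$, the distance from $x_j$ to both ends of the $j$th side is at least $\varepsilon^2w_j(A)$. At each depth, the points violating this have measure at most $2p\varepsilon^2$. By Fubini's theorem and Markov's inequality,
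$$\mathcal E(\varepsilon)=\{x:\mathbb P(x\text{ is not clear})>\varepsilon\}\qquad\text{has measure }\tilde O(\varepsilon). \tag{3}$$
Fix $x\notin\mathcal E(\varepsilon)$. Considering the root shows that $x$ is at distance at least $\varepsilon^2$ from the boundary.

Call a box *local* if it lies in a box centered at $x$ with volume at most $k^{1+a}/s$ and diameter at most $k^{-1/2-2a}$. The union $\mathcal R$ of all local boxes is contained in $\{z\in[0,1]^p:\prod_j|z_j-x_j|\le k^{1+a}/s\}$, so $|\mathcal R|\lesssim k^{1+a}/s$.

Replace $q(z,y)$ by $q(x,y)$ for $z\in\mathcal R$ and normalize. Let $\mathbb P^\circ$ be the law of $(Z,\Theta)$ under this density. By (D2), the squared Hellinger distance for one observation is at most $C|\mathcal R|k^{-1-4a}$. Hence
$$\|\mathbb P-\mathbb P^\circ\|_{TV}\le k^{-a}. \tag{4}$$
Lemmas 5 and 6 also hold under $\mathbb P^\circ$, with $\Omega$ defined for that law. We work under $\mathbb P^\circ$ unless stated otherwise.

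Until Section A.6, $f$ is real-valued. Subtract constants so that $\phi(Y)$ and $f(Y)$ have conditional mean zero at $x$. This does not change the splits. With $\mu^\circ(z)=\mathbb E^\circ[f(Y)\mid X=z]$, which vanishes on $\mathcal R$, put
$$S(R)=\sum_{X_i\in R}\phi(Y_i),\qquad F(R)=\sum_{X_i\in R}\big(f(Y_i)-\mu^\circ(X_i)\big).$$
Let $\bar s\asymp s$ be $s$ times the density of $X$ on $\mathcal R$. On $\Omega$, every local box satisfies
$$\big|N(R)-\bar s|R|\big|+\|S(R)\|+|F(R)|\lesssim\sqrt{s|R|}+1. \tag{5}$$
The bound on $F$ holds for all boxes.

### A.2 Greedy Cuts Have a Margin

For cuts $\mathbf c=(j,t)$ and $\mathbf c'=(j',t')$ of $A$, put $D(\mathbf c,\mathbf c')=|t-t'|/w_j(A)$ if $j=j'$, and $D(\mathbf c,\mathbf c')=1$ otherwise. A node with $N$ observations and chosen cut $\mathbf c$ is *$\eta$-stable* if:

- **(S1)** the size of each child differs by at least $\eta N$ from both $\max(\alpha N,k)$ and $2k$;
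- **(S2)** every admissible $\mathbf c'$ with $D=D(\mathbf c,\mathbf c')\ge k^{-1/2}$ satisfies $\Gamma(\mathbf c)-\Gamma(\mathbf c')\ge\eta\sqrt D$.

**Lemma 7.** *There is $C_2\ge2$ such that the following holds for $\eta=\varepsilon^{C_2}$ and each fixed $z$. Except with probability $\tilde O(\varepsilon)$, every non-leaf node that contains $z$ and has a local parent is $\eta$-stable.*

*Proof.* We show that, except with probability $\tilde O(\varepsilon)$, all local nodes containing $z$ with $N-2k\ge\varepsilon N$ are $\eta_0$-stable, where $\eta_0\le\varepsilon^2$ is a fixed power of $\varepsilon$. This suffices. If $N-2k<\varepsilon N$, both children are leaves. Otherwise (S1) shows that a non-leaf child of size $N'$ has $N'-2k\ge\eta_0N'$. A second application, with $\eta_0$ in place of $\varepsilon$, then proves the lemma.

*Step 1: removing the selection of the node.* Fix a coordinate $j$ and an open interval $I$. Let $\mathcal G$ be generated by $\Theta$ and the data, where each value $X_{ij}\in I$ is replaced by the information that it lies in $I$. Consider the modified tree in which cuts $(j,t)$ with $t\in I$ are forbidden, and a node with no remaining admissible cut is a leaf. This tree is $\mathcal G$-measurable.

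Suppose that $A$ is a node of the original tree whose $j$th side contains $I$. No ancestor of $A$ used a forbidden cut. Hence $A$ is also a node of the modified tree, at the same position.

Let $I$ range over the $O(\log s)$ intervals with endpoints in $z_j+2^{-l}\{-C,\dots,C\}$ for some $0\le l\le C\log s$. On $\Omega$, every node $A\ni z$ has such an interval inside its $j$th side, with at most $\alpha N/2$ of its observations on either side of $I$.

By a union bound over $j$, $I$ and the depth, it is enough to treat one $\mathcal G$-measurable local node $A$ with these properties and with $N-2k\ge\varepsilon N$. We must bound the probability that its best cut, among all admissible cuts, is along $j$ and violates (S1) or (S2). Given $\mathcal G$, the erased coordinates of its observations are independent and uniform on $I$, because $A$ is local. Their order is therefore uniformly random.

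List the vectors $\phi(Y_i)-S(A)/N$ of the node in the order of coordinate $j$ as $\xi_1,\dots,\xi_N$. We may restrict to the $\mathcal G$-measurable event $\max_i\|\xi_i\|\lesssim1$, which contains $\Omega$. Put
$$S_r=\sum_{i\le r}\xi_i,\qquad b_r=\sqrt{\frac N{r(N-r)}},\qquad G_r=b_r\|S_r\|,\qquad e_r=\frac{S_r}{\|S_r\|},$$
with $e_r$ a fixed unit vector if $S_r=0$. The score at rank $r$ is $G_r^2$. The admissible ranks form an interval of length at least $\varepsilon N/2$, on which $b_r\asymp N^{-1/2}$. Let $r^*$ be the best admissible rank and $\Sigma=\operatorname{Cov}(\phi(Y)\mid X=x)$.

Any $\ell$ consecutive observations are those of a local box. On $\Omega$, their sums therefore satisfy
$$\Big\|\sum\xi_i\Big\|\lesssim\sqrt\ell,\qquad\Big\|\sum\xi_i\otimes\xi_i-\ell\,\Sigma\Big\|\lesssim\sqrt\ell. \tag{6}$$

*Step 2: the partial sums rarely stay low.*

**Claim.** Let $r_0$ and $r_0+\ell$ be $\mathcal G$-measurable admissible ranks. Let $e$ be a unit vector determined by $\mathcal G$ and $\xi_1,\dots,\xi_{r_0}$, and let $\theta$ be a constant or a fixed power of $\varepsilon$. For $u\ge\max(1,\ell/\sqrt N)$,
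$$\mathbb P^\circ\Big(\Omega,\ \langle e,\Sigma e\rangle\ge\theta,\ \max_{r\le\ell}\langle e,S_{r_0+r}-S_{r_0}\rangle\le u\ \Big|\ \mathcal G\Big)\lesssim\frac u{\sqrt{\theta\ell}}. \tag{7}$$
The same holds with the order of the observations reversed.

*Proof of the claim.* Reveal the observations in order. The unrevealed ones in $I$ always form a run of at least $\alpha N/2$ consecutive observations. On the event in (7), (6) shows that the next increment has conditional mean $\tilde O(N^{-1/2})$ and conditional variance at least $\theta/2$. Stop as soon as one of these two predictable bounds fails.

The accumulated drift is $\tilde O(u)$. On the event in (7), the martingale part thus stays below a level $u'=\tilde O(u)$, which we choose to bound its increments as well. We may assume that $y=\sqrt{\theta\ell}\ge u'$. Stop also when the martingale leaves $[-y,u']$.

The stopped martingale has mean zero and lies in $[-2y,2u']$. It therefore exits below with probability at most $2u'/y$, and its second moment is at most $4u'y$. By the variance bound, it makes all $\ell$ steps with probability at most $8u'y/(\theta\ell)$. Adding the two probabilities gives (7). □

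Apply (7) at the smallest admissible rank, with the leading eigenvector of $\Sigma$, $\theta=1/M$, $\ell=\lfloor\varepsilon^2N\rfloor$ and $u=2\varepsilon^2\sqrt N$. It shows that
$$G_{r^*}\ge\varepsilon^2\quad\text{except with probability }\tilde O(\varepsilon). \tag{8}$$

From now on $\theta=\varepsilon^{7M}$. Let $\Pi$ project onto the eigenspaces of $\Sigma$ with eigenvalues below $2\theta$. This is the projection included in $\Omega$, once for each application of the argument. By (K2), these eigenvalues sum to at most $\varepsilon^6$, so $\|\Pi S_r\|\lesssim\varepsilon^3\sqrt N$ on $\Omega$. For admissible $r$ it follows that
$$G_r\ge\varepsilon^2/2\quad\Longrightarrow\quad\langle e_r,\Sigma e_r\rangle\ge\theta. \tag{9}$$

*Step 3: proof of (S1).* Fix a $\mathcal G$-measurable admissible rank $r_0$, and put $\zeta=\varepsilon\theta$ and $\ell=\lfloor\zeta^2N\rfloor$. One of $r_0\pm\ell$ is admissible, say $r_0+\ell$.

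Suppose that $|r^*-r_0|\le\zeta^4N$. Then $G_{r_0}\ge G_{r^*}-\tilde O(\zeta^2)$ by (6), so (8) and (9) apply to $e=e_{r_0}$. For $r\le\ell$,
$$b_{r_0+r}\langle e,S_{r_0+r}\rangle\le G_{r^*}\le b_{r_0}\langle e,S_{r_0}\rangle+\tilde O(\zeta^2).$$
Since $b_{r_0+r}/b_{r_0}=1+O(\zeta^2)$, this gives $\langle e,S_{r_0+r}-S_{r_0}\rangle\le\tilde O(\zeta^2\sqrt N)$. By (7), this has probability $\tilde O(\zeta/\sqrt\theta)=\tilde O(\varepsilon)$.

Take for $r_0$ the two extreme admissible ranks and the admissible ranks nearest to $2k$ and $N-2k$. This proves (S1) with the constant $\zeta^4$.

*Step 4: proof of (S2).* Fix a power of two $\ell\in[k^{1/3},\alpha N/8]$ and put $u=\varepsilon\theta^2\sqrt{\ell/N}$. Divide the ranks into consecutive blocks $B_m$ of length $\ell$. Consider a block that contains an admissible rank, and let $r$ be its best such rank. Define $V_m$ as $G_r$ minus the largest value of $\sqrt\Gamma$ over all admissible cuts, in any candidate coordinate, other than the ranks in $B_{m-1}\cup B_m\cup B_{m+1}$. An empty maximum is zero. At most two of the $V_m$ are positive.

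Choose $i\in B_{m-1}$ and $i'\in B_{m+1}$ uniformly and exchange $\xi_i$ and $\xi_{i'}$. Both observations lie in $I$, so this preserves the law given $\mathcal G$. It does not change the cuts outside the three blocks. The new value of $V_m$ is therefore at least $V_m+\Delta$, where
$$\Delta=b_r\langle e_r,\xi_{i'}-\xi_i\rangle .$$
We have $|\Delta|\lesssim N^{-1/2}$, and hence $|\Delta|\le u$.

Write $\operatorname{av}$ for the average over $(i,i')$. On $\Omega$, (6) gives $|\operatorname{av}\Delta|\lesssim(N\ell)^{-1/2}$. If also $G_r\ge\varepsilon^2$, then $\operatorname{av}\Delta^2\ge c\theta/N$ by (6) and (9). In that case
$$2\operatorname{av}\Delta_+\ge\frac{\operatorname{av}\Delta^2}{\max|\Delta|}-|\operatorname{av}\Delta|\gtrsim\frac\theta{\sqrt N},\qquad\text{so}\qquad\operatorname{av}\Delta_+^2\gtrsim\frac{\theta^2}N .$$

Let $\psi(y)=\int_{-\infty}^y\min(t_+,2u)\,dt$. This function is convex and nondecreasing, and $\psi'(y)\le2u\,1\{y>0\}$. Moreover,
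$$\psi(V_m+\Delta)-\psi(V_m)\ge\psi'(V_m)\Delta+\tfrac12\Delta_+^2\,1\{0\le V_m\le u\}.$$
The left side has nonpositive conditional expectation, because the exchange preserves the law. Up to the negligible contribution of $\Omega^c$, we obtain
$$\mathbb P^\circ(\Omega,\ G_r\ge\varepsilon^2,\ 0\le V_m\le u\mid\mathcal G)\lesssim\frac{u\,(N\ell)^{-1/2}}{\theta^2/N}\,\mathbb P^\circ(V_m>0\mid\mathcal G)=\varepsilon\,\mathbb P^\circ(V_m>0\mid\mathcal G).$$
The sum over $m$ is $\tilde O(\varepsilon)$, and there are $O(\log s)$ values of $\ell$.

Suppose that none of these events occurs, that (8) holds, and that the best cut is along $j$. An admissible competitor at distance $D\ge k^{-1/2}$ lies outside the three blocks around $r^*$ for some allowed $\ell\asymp DN$, by (5). Its value of $\sqrt\Gamma$ is thus smaller by at least $c\varepsilon\theta^2\sqrt D$. By (8), its score is smaller by at least $c\varepsilon^3\theta^2\sqrt D$. This proves (S2), and we may take $\eta_0=\zeta^4$. ∎

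### A.3 Stability of the Tree

Put $\rho=\eta^3$ and $\delta=\eta^8$. A box $A'$ is *$\rho$-close* to $A$ if the endpoints of its $j$th side are within $\rho\,w_j(A)$ of those of $A$, for all $j$. Primes refer to a second data set $Z'$.

The next lemma shows that a new cut is located far more accurately than the faces of the node being cut. Errors therefore do not accumulate along a path.

**Lemma 8.** *Let $Z\in\Omega$, and let $A,A'$ be local boxes with $A'$ $\rho$-close to $A$. Suppose that all boxes $R\subset A'$ satisfy*
$$|N(R)-N'(R)|+\|S(R)-S'(R)\|\lesssim\sqrt{\rho s|R|}+\sqrt{\delta s|A|}. \tag{10}$$
*Split $A$ using $Z$ and $A'$ using $Z'$, with the same candidates, and suppose that both nodes are $\eta$-stable. Then the cuts use the same coordinate $j$, and their thresholds differ by $\tilde O(\eta^6w_j(A))$. Corresponding children are either both leaves or both non-leaves.*

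*Proof.* Let $\mathbf c,\mathbf c'$ be the two chosen cuts, $D$ their distance and $N=N(A)$. Write $A_{\mathbf b}$ for the left part of $A$ under a cut $\mathbf b$.

For $\mathbf b\in\{\mathbf c,\mathbf c'\}$, the boxes $A_{\mathbf b}$ and $A'_{\mathbf b}$ differ by $O(1)$ boxes of volume $O(\rho|A|)$, and so do $A$ and $A'$. By (5) and (10), the corresponding counts differ by $\tilde O(\rho N)$ and the corresponding sums by $\tilde O(\sqrt{\rho N})$. By (S1), both cuts are admissible in both nodes.

Put
$$\mathbf y(\mathbf b)=\Big(\frac{N(A_{\mathbf b})}N,\ \frac1{\sqrt N}\Big[S(A_{\mathbf b})-\frac{N(A_{\mathbf b})}NS(A)\Big]\Big),$$
and define $\mathbf y'$ likewise. Then $\Gamma=\Phi(\mathbf y)$ with $\Phi(r,y)=\|y\|^2/(r(1-r))$. The first two derivatives of $\Phi$ are $\tilde O(1)$ on the convex region $\alpha\le r\le1-\alpha$, $\|y\|\lesssim1$, which contains all four points in question.

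At both cuts, $\|\mathbf y-\mathbf y'\|\lesssim\sqrt\rho$. Since $\Gamma'(\mathbf c)\le\Gamma'(\mathbf c')$, we get $\Gamma(\mathbf c)-\Gamma(\mathbf c')\lesssim\sqrt\rho$. If the coordinates were different, this would contradict (S2).

If $D<k^{-1/2}$, the bound on the thresholds is immediate. Otherwise, consider the parts of $A$ and $A'$ between the two thresholds. They have volume $O(D|A|)$ and differ by $O(1)$ boxes of volume $O(\rho D|A|)$. Applying (5) and (10) to them gives
$$\|\mathbf y(\mathbf c)-\mathbf y(\mathbf c')\|\lesssim\sqrt D,\qquad\|(\mathbf y-\mathbf y')(\mathbf c)-(\mathbf y-\mathbf y')(\mathbf c')\|\lesssim\sqrt{\rho D}+\sqrt\delta .$$
Integrate $\nabla\Phi$ along the segment from $\mathbf y(\mathbf c')$ to $\mathbf y(\mathbf c)$ and along the corresponding segment for $\mathbf y'$. With (S2), this yields
$$\eta\sqrt D\le[\Gamma(\mathbf c)-\Gamma(\mathbf c')]-[\Gamma'(\mathbf c)-\Gamma'(\mathbf c')]\lesssim\eta^{3/2}\sqrt D+\eta^4 .$$
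Hence $D\lesssim\eta^6$. The sizes of corresponding children now differ by $\tilde O(\rho N)$, so (S1) gives the last assertion. ∎

We next choose a neighborhood of $x$ that is adapted to the shape of the nodes. Put
$$\vartheta=\delta\varepsilon^{6C_1+3},\qquad u_0=\varepsilon^{-2}\vartheta^{-p},\qquad v=u_0^{C_1+1}k/s .$$
Let $A^*$ be the first node on the path to $x$ with volume at most $v$. Let $H_j$ be the largest power of two not exceeding $\varepsilon^3w_j(A^*)$. For a fixed vector $h$, let $\chi$ be the indicator that $A^*$ exists and $H=h$, and define
$$Q_0=\prod_j[-h_j,h_j],\qquad Q_1=x+Q_0,\qquad Q_2=x+\varepsilon^2Q_0,\qquad W=\delta\varepsilon^{6C_1}Q_0 .$$

Call $(Z,\Theta)$ *typical* if the following hold:

- $Z\in\Omega$, the point $x$ is clear, and $\operatorname{diam}L(x)\le k^{-1/2-3a}$;
- the conclusion of Lemma 6(b) holds at $x$ for $u=\varepsilon^{-6}$ and $u=u_0$;
- the conclusion of Lemma 7 holds at $x$.

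By (3), (4) and these lemmas, the outcome is typical except with probability $\tilde O(\varepsilon)$.

For a typical outcome, $|A^*|\asymp v$. Each side of the parent of $A^*$ is at most $Csv/k$ times the corresponding side of $L(x)$, so this parent is local. If also $\chi=1$, then $Q_1\subset A^*$ and
$$w_j(W)\ge\vartheta\,w_j(A^*),\qquad w_j(L(x))\le w_j(A^*)/u_0\le\varepsilon^2w_j(W). \tag{11}$$
We only consider dyadic $h\in[s^{-2},1]^p$ for which $Q_1$ is local. There are $\tilde O(1)$ such vectors, and their indicators $\chi$ sum to one on typical outcomes.

Fix $h$ and $Q\in\{Q_1,Q_2\}$. We perturb the covariates in $Q$ in one of two ways, keeping the responses and $\Theta$ fixed.

- *Translation.* Shift all points of $Q$ by a fixed $\tau\in W$, treating $Q$ as a torus.
- *Relocation.* Independently with probability $\rho$, give each point of $Q$ a new uniform position in $Q$. In this case set $\tau=0$.

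Both perturbations preserve $\mathbb P^\circ$.

**Lemma 9.** *For either perturbation, the following holds except with probability $\tilde O(\varepsilon)$. Both outcomes are typical, $\chi'=\chi$, and if $\chi=1$, then $L'(x+\tau)-\tau$ is $\eta^4$-close to $L(x)$.*

*Proof.* Assume that both outcomes are typical, that the conclusion of Lemma 7 holds for $Z'$ at $x+\tau$, and that $\chi=1$.

*Above $A^*$.* Let $A\supsetneq A^*$ be a node of both trees. Since $x$ is clear in both, a chosen cut along $j$ is at distance at least $\varepsilon^2\alpha'w_j(A)>h_j$ from $x_j$. Both chosen cuts thus miss $Q$. The cuts that miss $Q$ have the same thresholds, scores and admissibility for $Z$ and $Z'$. The two chosen cuts therefore coincide.

By induction, $A^*$ is common to both trees and $\chi'=1$. Since $\mathbb E^\circ\chi=\mathbb E^\circ\chi'$, this also gives $\mathbb P^\circ(\chi\ne\chi')\lesssim\varepsilon$.

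*Condition (10) for relocation.* Let $U_i$ be $(1,\phi(Y_i))$ if point $i$ is relocated and zero otherwise. Apply Lemma 5 with the old positions and with the new ones. The expected sums over a box $R$ agree, and the fluctuations are $\tilde O(\sqrt{\rho s|R|}+1)$. This gives (10).

*Condition (10) for translation.* Let $A^{**}$ be the first node on the path to $x$ that lies in $x+\frac18(Q-x)$. It exists by (11). By Lemma 6(b) with $u=\varepsilon^{-6}$, we have $|A^{**}|\ge\alpha'\varepsilon^{6C_1}|A^*|$. Hence $|\tau_j|\le\delta\,w_j(A^{**})$ for all $j$.

Let $A^{**}\subsetneq A\subset A^*$, let $A'$ be $\rho$-close to $A$, and let $R\subset A'$. The set $R\cap Q$ and its preimage under the shift have equal volume. They differ by $O(1)$ local boxes of volume $O(\delta|A|)$. Thus (5) gives (10).

From $A^{**}$ onward, translate $Z'$ and its nodes by $-\tau$. The splitting rule commutes with translations, and the translated data coincide with $Z$ on $x+\frac12(Q-x)$. The left side of (10) is then zero.

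*Below $A^*$.* We show by induction that corresponding nodes on the two paths are $\eta^4$-close. The faces of $A^*$ agree. By Lemma 8, a face created by cutting $A$ along $j$ is displaced by $\tilde O(\eta^6w_j(A))$. Since $x$ is clear, any later node on the path that has this face has width at least $\varepsilon^2\alpha'w_j(A)$. The relative displacement is therefore $\tilde O(\eta^6/\varepsilon^2)=\tilde O(\eta^5)$ in all these nodes.

For the same reason, the translation by $-\tau$ adds at most $\delta/\varepsilon^2$ to the relative displacement of the faces of $A^{**}$. The total is below $\eta^4$. As $x$ is clear, $x+\tau$ lies in the corresponding node of the untranslated second tree. By Lemma 8, the two paths end at the same depth. ∎

### A.4 The Bias

Let $\tilde T(z)$ be $T(z)$ clipped at $\pm(\log s)^Ck^{-1/2}$. Choose $C$, independently of $\varepsilon$, so large that on $\Omega$, under either law, no leaf average of the residuals exceeds this level. Under $\mathbb P^\circ$, local leaves are then not clipped on $\Omega$. Under $\mathbb P$, we have $|T(x)-\tilde T(x)|\le C\operatorname{diam}L(x)$ on $\Omega$. Lemma 6(a) gives
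$$\big\|\mathbb E_\Theta[T(x)-\tilde T(x)]\big\|_{L^2(\mathbb P)}\le Ck^{-1/2-4a}. \tag{12}$$

For a statistic $\Psi(z)$, write $[\Psi]_W$ for its average over $z\in x+W$. Suppose that $|\Psi|\lesssim b$ on $\Omega$. Suppose also that, for each translation, $\chi|\Psi'(x+\tau)-\Psi(x)|\lesssim\varepsilon b$ on the event of Lemma 9. Since translations preserve the law, averaging over $\tau\in W$ gives
$$\mathbb E^\circ\big[\chi\Psi(x)\big]=\mathbb E^\circ\big[\chi\,[\Psi]_W\big]+\tilde O(\varepsilon b). \tag{13}$$
This applies to $\Psi=\tilde T$ with $b=k^{-1/2}$. Indeed, by (5), the averages over $L(x)$ and over an $\eta^4$-close box differ by $\tilde O(\eta^2k^{-1/2})$.

Let $\partial$ be the union of the leaves that meet $x+W$ but are not contained in it.

**Lemma 10.** *We have*
$$\mathbb E^\circ\big[\chi\,|\partial|;\text{ typical}\big]\lesssim\varepsilon|W|,\qquad\mathbb E^\circ\big[\chi\,\big|[\tilde T]_W\big|\big]\lesssim\varepsilon k^{-1/2}. \tag{14}$$
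*Consequently, $|\mathbb E\,T(x)|\lesssim\varepsilon k^{-1/2}$ under the original law.*

*Proof.* Consider a typical outcome with $\chi=1$. Then $\partial\subset A^*\subset x+2\varepsilon^{-3}Q_0$, and the last box has volume $(2/\vartheta)^p|W|$. Apply Lemma 6(b) with $u=u_0$ at each point $z$ of this box. The points where its conclusion fails have expected volume $\tilde O(\varepsilon^2|W|)$. At the other points of $A^*$, we have $w_j(L(z))\le\varepsilon^2w_j(W)$ for all $j$. Such a point belongs to $\partial$ only if it lies in a neighborhood of the boundary of $x+W$ of volume $O(\varepsilon^2|W|)$. This proves the first bound.

By (5), a local leaf $L$ satisfies $\int_L\tilde T=F(L)/\bar s+\tilde O(|L|/k)$. It also satisfies $|F(L\cap(x+W))|/\bar s\lesssim|L|k^{-1/2}$. Summing over the leaves that meet $x+W$ gives
$$[\tilde T]_W=\frac{F(x+W)}{\bar s|W|}+\tilde O\Big(\frac1k+\frac{|\partial|}{|W|\sqrt k}\Big).$$
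The first term is $\tilde O(\varepsilon k^{-1/2})$ by (5) and (11). This proves the second bound.

Now use (13), sum over $h$, and apply (4) and (12). ∎

### A.5 The Hájek Projection

We first show that selection cannot remove the noise from a leaf. We then find a linear statistic that is correlated with this noise.

**Lemma 11.** *There is $C_3$ such that $\mathbb E^\circ\tilde T(x)^2\ge\varepsilon^{C_3}/k$.*

*Proof.* Choose $h$ with $\mathbb E^\circ\chi\gtrsim1$ and use relocation in $Q_1$. Condition on a typical $(Z,\Theta)$ with $\chi=1$, and put $L=L(x)$.

The difference $F'(L)-F(L)$ is a sum of independent terms of size $\tilde O(1)$. By (11), each point of $L$ leaves $L$ with probability between $\rho/2$ and $\rho$. Since $f$ is regular, the conditional variance is at least $c\rho\sum_{X_i\in L}f(Y_i)^2\ge c\rho k$. By the Berry–Esseen theorem, $|F'(L)-F(L)|\ge c\sqrt{\rho k}$ with conditional probability at least $1/2$.

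On the event of Lemma 9, (5) for both data sets gives
$$\tilde T'(x)-\tilde T(x)=\frac{F'(L)-F(L)}{N(L)}+\tilde O(\eta^2k^{-1/2}).$$
Since $\sqrt\rho=\eta^{3/2}$, we get $\mathbb E^\circ(\tilde T'(x)-\tilde T(x))^2\gtrsim\rho/k$. The two predictions have the same law, so the left side is at most $4\mathbb E^\circ\tilde T(x)^2$. ∎

**Lemma 12.** *There is a statistic $\Lambda=\sum_{i\le s}\lambda(Z_i)$ such that, under the original law,*
$$\operatorname{Var}\Lambda\lesssim\frac1{\varepsilon k},\qquad\operatorname{Cov}(\tilde T(x),\Lambda)=\mathbb E^\circ\tilde T(x)^2+\tilde O(\sqrt\varepsilon/k).$$

*Proof.* Let $B$ be a box centered at the origin with $s|B|\ge\varepsilon k$. Put $\Lambda_B(z)=F(z+B)/(\bar s|B|)$, and let $\bar\Lambda_B(z)$ be the average of $\Lambda_B$ over $L(z)$. Both are $\tilde O((\varepsilon k)^{-1/2})$ on $\Omega$.

**Claim.** We have
$$\mathbb E^\circ[\tilde T(x)\Lambda_B(x)]=\mathbb E^\circ[\tilde T(x)\bar\Lambda_B(x)]+\tilde O(\sqrt\varepsilon/k). \tag{15}$$

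*Proof of the claim.* It suffices to prove this with a factor $\chi$ on both sides, for each $h$.

Suppose first that $B\subset\frac12Q_0$, and translate in $Q_1$. Then $\Lambda_B'(z+\tau)=\Lambda_B(z)$ for $z\in x+W$. By Lemma 9 and (11), identity (13) applies to both $\tilde T\Lambda_B$ and $\tilde T\bar\Lambda_B$, with $b=\varepsilon^{-1/2}/k$. These two functions have the same integral over each leaf, because $\tilde T$ is constant there. Their averages over $x+W$ thus differ by $\tilde O(b|\partial|/|W|)$, and (14) gives the claim.

Otherwise $w_j(B)>h_j$ for some $j$, and we show that both sides are small. Since $|(x+B)\cap Q_2|\le2\varepsilon^2|B|$, the observations in $Q_2$ contribute $\tilde O(\sqrt{\varepsilon/k})$ to $\Lambda_B(x)$. The remainder $\Lambda^{\rm out}$ is unchanged by translations in $Q_2$. Apply (13) to $\Lambda^{\rm out}\tilde T(z)$ and then use (14). This bounds the left side by $\tilde O(\sqrt\varepsilon/k)$.

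For the right side, $\bar\Lambda_B(x)$ weights the residuals by the convolution of the uniform densities on $B$ and $L(x)$. Convolution is commutative in each coordinate. Hence $\bar\Lambda_B(x)$ is also an average of values of $\Lambda_{B'}$, where $w_i(B')=\max\{w_i(B),w_i(L(x))\}$. By (11), $|B'|\ge\varepsilon^{-2}|L(x)|$. Thus $|\bar\Lambda_B(x)|\lesssim\varepsilon k^{-1/2}$, which bounds the right side. □

We now combine boxes so that leaves of every shape are reproduced. Choose $J$ with $\varepsilon k\le s2^{-J}<2\varepsilon k$. For $0\le l\le J$, let $\mathsf u_l$ be the uniform law on $[-2^{-l-1},2^{-l-1}]$. Let $\mathsf u_{J+1}$ be the unit mass at zero, and let $\mathsf u_{-1}=0$. For $\mathbf l\in\{0,\dots,J+1\}^p$, put
$$\mathsf d_{\mathbf l}=\bigotimes_{j=1}^p(\mathsf u_{l_j}-\mathsf u_{l_j-1}),\qquad|\mathbf l|=\sum_jl_j .$$
These signed measures sum to the unit mass at the origin. Their sum over $|\mathbf l|\le J$ is a signed sum of $\tilde O(1)$ uniform laws on centered boxes $B$ with $s|B|\ge\varepsilon k$. Let $\Lambda$ and $\bar\Lambda$ be the corresponding signed sums of $\Lambda_B(x)$ and $\bar\Lambda_B(x)$. With $L=L(x)$,
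$$\bar s|L|\,\bar\Lambda=\sum_{|\mathbf l|\le J}\int F(L+t)\,\mathsf d_{\mathbf l}(dt)=F(L)-\sum_{|\mathbf l|>J}\int F(L+t)\,\mathsf d_{\mathbf l}(dt).$$

If $l_j\ge1$, the $j$th factor of $\mathsf d_{\mathbf l}$ has mass zero and is supported on $|t_j|\le2^{-l_j}$. In that coordinate, we may subtract the indicator of the unshifted side of $L$ from that of the shifted side. The result is a difference of two indicators of intervals of length at most $2^{-l_j}$.

Each integral in the last sum is therefore a signed mixture, of bounded total mass, of values $F(R)$ with $|R|\le2^{-J}$. By (5), the sum is $\tilde O(\sqrt{\varepsilon k})$. Hence $\bar\Lambda=\tilde T(x)+\tilde O(\sqrt{\varepsilon/k})$ on typical outcomes, and (15) gives
$$\mathbb E^\circ[\tilde T(x)\Lambda]=\mathbb E^\circ\tilde T(x)^2+\tilde O(\sqrt\varepsilon/k).$$

It remains to return to $\mathbb P$. Since $|\mu-\mu^\circ|\le Ck^{-1/2-2a}$, we have $|\mathbb E\Lambda|\lesssim k^{-1/2-2a}$. Under both laws, $\Lambda$ has second moment $\tilde O(1/(\varepsilon k))$. By (4) and Cauchy–Schwarz, the two expectations of $\tilde T(x)\Lambda$ differ by $\tilde O(k^{-1-a/2}\varepsilon^{-1/2})$. Both this term and $\mathbb E\tilde T(x)\,\mathbb E\Lambda$ are $\tilde O(\sqrt\varepsilon/k)$. ∎

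**Proof of Theorem 1.** Put $\varepsilon_1=\nu^{1/(64(C_3+1))}$ and $\varepsilon_2=\varepsilon_1^{2C_3+2}$. With $c_*=c_0$ and $C_*=64(C_3+1)C_0$, condition (F4) ensures that $\nu$, $\varepsilon_1$ and $\varepsilon_2$ satisfy (2). Let
$$\mathcal E_n=\mathcal E(\nu)\cup\mathcal E(\varepsilon_1)\cup\mathcal E(\varepsilon_2).$$
By (3), its measure is at most $\nu^c$. Lemma 10 with $\varepsilon=\nu$ bounds the bias.

Neither $\mathbb P^\circ$ nor $\tilde T$ depends on $\varepsilon$. Lemma 11 with $\varepsilon_1$ and Lemma 12 with $\varepsilon_2$ therefore give $\operatorname{Cov}(\tilde T(x),\Lambda)\ge\varepsilon_1^{C_3}/(2k)$. Since $\Lambda$ is a sum of functions of single observations, this covariance is unchanged if $\tilde T(x)$ is replaced by its Hájek projection. By Cauchy–Schwarz,
$$s\operatorname{Var}\big(\mathbb E[\tilde T(x)\mid Z_1]\big)\ge\frac{\operatorname{Cov}(\tilde T(x),\Lambda)^2}{\operatorname{Var}\Lambda}\ge\frac{\varepsilon_1^{4C_3+3}}k .$$
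By (12), the Hájek projections of $T(x)$ and $\tilde T(x)$ differ by at most $Ck^{-1/2-4a}$ in $L^2$. The bound thus holds for $T(x)$ with numerator $\varepsilon_1^{4C_3+4}=\nu^{1/16}$. ∎

### A.6 From Trees to Forests

We now work under $\mathbb P$ and allow $f$ to be Hilbert space-valued. We use the following consequence of the Hoeffding decomposition (Ćevid et al., 2022; Näf et al., 2023, Appendix A). Let $\mathcal K$ be a symmetric, square-integrable, Hilbert space-valued kernel of order $s$, and put $\mathcal K_1(Z_1)=\mathbb E[\mathcal K\mid Z_1]-\mathbb E\mathcal K$. Then $s\mathbb E\|\mathcal K_1\|^2\le\mathbb E\|\mathcal K\|^2$, and the U-statistic $U_m$ on $m\ge s$ observations satisfies
$$\mathbb E\Big\|U_m-\mathbb E\mathcal K-\frac sm\sum_{i\le m}\mathcal K_1(Z_i)\Big\|^2\le\frac{s^2}{m^2}\,\mathbb E\|\mathcal K\|^2. \tag{16}$$

**Proof of Theorems 2 and 3.** Take $\mathcal K=(\mathbb E_\Theta T(x)-\mu(x))1_\Omega$. The indicator changes the kernel, and hence the forest, by $O(s^{-2})$ in $L^2$. Lemmas 5 and 6(a) give $\|\mathcal K\|\lesssim k^{-1/2}$.

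Lemma 10 did not use the lower bound on the variance of $f$. Applying it to $\langle e,f\rangle$ for all unit vectors $e$ gives $\|\mathbb E\mathcal K\|\lesssim\nu k^{-1/2}$.

Put $\zeta_i=\sqrt{k\nu}\,\mathcal K_1(Z_i)$. These variables are i.i.d. and centered, with
$$\|\zeta_i\|\lesssim\sqrt\nu,\qquad n\mathbb E\|\zeta_1\|^2\lesssim1.$$
By Theorem 1, the largest eigenvalue $\gamma$ of $n\operatorname{Cov}(\zeta_1)$ is at least $\nu^{1/16}/2$.

Let $\varsigma_i=2\cdot1\{i\in\mathcal S\}-1$. Apply (16) to the full sample and, conditionally on $\mathcal S$, to the half-sample. This gives
$$\sqrt{k/\nu}\,\big(\hat\mu_n(x)-\mu(x)\big)=\sum_i\zeta_i+R_n,\qquad\sqrt{k/\nu}\,\big(\hat\mu_n^{\mathcal S}(x)-\hat\mu_n(x)\big)=\sum_i\varsigma_i\zeta_i+R_n^*, \tag{17}$$
where $\mathbb E\|R_n\|^2+\mathbb E\|R_n^*\|^2\lesssim\nu$. In the second identity we replaced $n/|\mathcal S|$ by $2$, at a cost of $\tilde O(1/n)$ in mean square. The event $|\mathcal S|<n/4$ has exponentially small probability.

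For real-valued $f$, we have $\gamma=n\mathbb E\zeta_1^2$. The remainders in (17) are $o(\sqrt\gamma)$ in $L^2$, and $\zeta_i^2/\gamma\lesssim\nu^{15/16}$, which tends to zero faster than any hidden logarithmic factor grows. Lindeberg's theorem gives Theorem 2. Moreover, $\mathbb E^*(\sum\varsigma_i\zeta_i)^2=\sum\zeta_i^2$, and $\sum\zeta_i^2/\gamma\to1$ in probability by Chebyshev's inequality. This gives Theorem 3(i).

For (ii), let $\mathcal N$ be a centered Gaussian element with covariance $n\operatorname{Cov}(\zeta_1)$. Fix $u'\in(0,1)$, let $r\lesssim1$ be the $u'$-quantile of $\|\mathcal N\|$, and put $\Delta=\nu^{1/8}$. Since $\|\mathcal N\|^2$ is the sum of $\gamma\chi_1^2$ and an independent variable,
$$\mathbb P\big(\big|\|\mathcal N\|-r\big|\le4\Delta\big)\le C\sqrt{(r+\Delta)\Delta/\gamma}\to0. \tag{18}$$

Take a smooth $\psi_0:\mathbb R\to[0,1]$ that equals one on $(-\infty,0]$ and zero on $[1,\infty)$. For $r'=r\pm2\Delta$, put
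$$\psi(y)=\psi_0\Big(\frac{\sqrt{\Delta^2+\|y\|^2}-r'}\Delta\Big).$$
This function lies between the indicators of the balls of radii $r'-\Delta$ and $r'+\Delta$. Its third derivative is $O(\Delta^{-3})$. Replacing the summands one at a time by Gaussian ones shows that $\mathbb E\psi(\sum\zeta_i)$ and $\mathbb E\psi(\sum\varsigma_i\zeta_i)$ both equal $\mathbb E\psi(\mathcal N)+\tilde O(\sqrt\nu\,\Delta^{-3})$, and this error tends to zero.

To pass to the conditional law, we use two independent sign sequences, as in Hoeffding (1952). The pair $(\sum\varsigma_i\zeta_i,\sum\varsigma_i'\zeta_i)$ has the covariance of two independent copies of $\mathcal N$. The same replacement, applied to $\psi\otimes\psi$, shows that the variance of $\mathbb E^*\psi(\sum\varsigma_i\zeta_i)$ tends to zero.

The remainders in (17) are $o_p(\Delta)$. By (18), the norm of the first statistic in (17) is thus at most $r$ with probability tending to $u'$. The same holds for the second statistic conditionally on the data, in probability. Taking $u'$ on either side of $u$ brackets $\sqrt{k/\nu}\,\hat r_n$ between the corresponding Gaussian quantiles. Letting $u'\to u$ proves (ii). ∎

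**Proof of Corollary 4.** Let $\Sigma_n=\operatorname{Cov}\hat\mu_n(x)$. Apply Theorems 2 and 3(i) to $e_n^\top f$, where the unit vector $e_n$ is proportional to $\Sigma_n^{-1/2}e$ for a fixed $e$. The Cramér–Wold device and polarization give
$$\Sigma_n^{-1/2}(\hat\mu_n(x)-\mu(x))\xrightarrow{D}N(0,I),\qquad\Sigma_n^{-1/2}\hat\Sigma_n\Sigma_n^{-1/2}\xrightarrow{p}I.$$
The eigenvalues of $\Sigma_n$ lie between $c\nu^{17/16}/k$ and $\tilde O(\nu/k)$. In probability, the Taylor remainder of $g$ is $\tilde O(\nu/k)$, and replacing $J$ by $\hat J$ changes the covariance estimate by $\tilde O((\nu/k)^{3/2})$. Both are negligible after standardization. ∎

## Appendix B. Additional Discussion on Assumptions

**Smoothness.** Suppose that the density of $X$ is Lipschitz and satisfies (D1). Then (D2) requires the conditional law of $Y$ to be Lipschitz in Hellinger distance. This covers Gaussian regression with Lipschitz mean and standard deviation, the latter bounded below. It also covers location models with a Lipschitz mean and finite Fisher information, and classification with Lipschitz class probabilities bounded away from zero.

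**Features.** The decay condition in (K2) holds for every finite-dimensional $\phi$, after increasing $M$. It also holds for the Gaussian kernel if $\sup_x\mathbb E[|Y|\mid X=x]<\infty$. To see this, round $Y$ to a grid of mesh $u$ in $[-1/u,1/u]^d$. Since $\phi$ is bounded and Lipschitz, this approximates $\phi(Y)$ with mean squared error $O(u)$ in a space of dimension $O(u^{-2d})$. Hence $\sum_i\min(\gamma_i,\theta)=O(u+\theta u^{-2d})$, and we take $u=\theta^{1/(2d+1)}$.

**Interval lengths.** The honest theory uses $s=n^\beta$ and gives standard errors of order $n^{-(1-\beta)/2}$, up to logarithms, under the condition
$$1-\beta<\frac{\omega_0}{1+\omega_0},\qquad\omega_0=\frac\pi p\,\frac{\log(1/(1-\alpha))}{\log(1/\alpha)}.$$
For uniform covariates, $2\omega\ge\omega_0$. We may therefore take $\kappa=1-\beta$, $k=\lfloor s^\kappa\rfloor$ and $s=\lfloor n/(\log n)^{C_*}\rfloor$ in (F4). Theorem 2 then gives the same order of standard error, up to logarithms.
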